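\documentclass[10pt]{article}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\caln}{{\mathcal N}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Amenable groups of cohomological dimension two\\
and projective modules of finite von Neumann dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely presented amenable group of cohomological dimension
two is a solvable Baumslag--Solitar group. This was known for elementary
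amenable groups, and for groups whose integral group ring has no zero divisors.
We also examine the principle behind the conditional results in this area,
namely that a projective $\bbZ G$-module of finite von Neumann dimension is
finitely generated. It holds for countable virtually residually $p$ groups,
whether or not they satisfy the Atiyah Conjecture. It fails for some amenable
groups, over which every real number in $(0,1)$ is the dimension of a
projective left ideal of $\bbZ G$.

\smallskip
\noindent
Key words: amenable group, cohomological dimension, von Neumann dimension,
flat module.\\
Mathematics Subject Classification 2020: 20J05, 20C07, 43A07.
\end{abstract}


\section{Notation}

We write $\hd G$ and $\cd G$ for the homological and cohomological dimension of
a group $G$ over $\bbZ$. Modules are left modules unless stated otherwise, and
$\varepsilon$ is the augmentation. For a $\bbZ G$-module $M$ put
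$$\dim_G M=\dim_{\caln(G)}\bigl(\caln(G)\otimes_{\bbZ G}M\bigr),$$
where $\caln(G)$ is the group von Neumann algebra and $\dim_{\caln(G)}$ is the
dimension function of \cite[Theorem 6.7]{Lueck2002}. For a prime $p$, a group is
\emph{residually $p$} if its homomorphisms to finite $p$-groups separate points.
It is \emph{locally $p$-indicable} if each non-trivial finitely generated
subgroup maps onto $\bbZ/p$. The first property implies the second.

A countable amenable group has a \emph{F{\o}lner sequence}, that is, a sequence
of non-empty finite subsets $\Phi$ with $|\Phi T\setminus\Phi|=o(|\Phi|)$ for
each finite $T\subset G$. The symbol $o(|\Phi|)$ always refers to such a
sequence. All but $o(|\Phi|)$ of the elements $x\in\Phi$ satisfy
$xT\subset\Phi$. A greedy choice shows:
\begin{equation}\label{eq:packing}
\begin{minipage}{0.8\textwidth}
for finite $T\neq\emptyset$, at least $|\Phi|/|T|^2$ elements $x\in\Phi$ can be
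chosen so that the sets $xT$ are pairwise disjoint.
\end{minipage}
\end{equation}

Let $S$ be a finite generating set of $G$, let $F$ be the free group on $S$, and
let $\bar w\in G$ be the image of $w\in F$. The Cayley graph has an edge from
$x$ to $xs$ for all $x\in G$ and $s\in S$. Its chain complex gives an exact
sequence
\begin{equation}\label{eq:relation}
0\to P\to\bbZ G^S\to\bbZ G\to\bbZ\to0,
\end{equation}
in which the module $P$ of cycles is the \emph{relation module}. Let
$c(w)\in\bbZ G^S$ be the chain of the path which starts at $1$ and spells $w$.
Then $c(vw)=c(v)+\bar v\,c(w)$, the boundary of $c(w)$ is $\bar w-1$, and
$P=\{c(w)\mid\bar w=1\}$. For a right module $Y$, the group $H_2(G;Y)$ is the
kernel of $Y\otimes_{\bbZ G}P\to Y^S$. The module $P$ is projective if
$\cd G\le2$, and $\bbZ G^S/P$ is flat if $\hd G\le1$. If $s\in S$ has infinite
order, the $s$-edges form a forest. Deleting the $s$-coordinate is then
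injective on cycles, both integrally and modulo $p$.

We use the following criterion \cite[Theorem 4.23]{Lam}. For a submodule $P$ of
a free module $C$,
\begin{equation}\label{eq:flat}
\begin{minipage}{0.8\textwidth}
$C/P$ is flat if and only if each finite subset of $P$ is fixed pointwise by
some homomorphism $\theta\colon C\to P$.
\end{minipage}
\end{equation}


\section{Review of Kropholler's question}

The following question is recorded in \cite{Degrijse}, where it is attributed to
Kropholler.

\begin{question}\label{que:Kropholler}
Must an amenable group of finite cohomological dimension be virtually solvable?
\end{question}

In dimension one the answer is yes, by Stallings' theorem \cite{Stallings}.
Gildenhuys \cite[Theorem 5]{Gildenhuys} showed that the solvable groups of
cohomological dimension two are the non-cyclic subgroups of $\bbQ$ and the
Baumslag--Solitar groups
$$BS(1,n)=\langle x,y\mid yxy^{-1}=x^n\rangle,\qquad n\neq0.$$
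Kropholler, Linnell and L\"uck proved that there are no further elementary
amenable examples \cite[Theorem 3 and Lemma 6]{KLL}.

For general amenable groups the known results are conditional. Suppose that $G$
is amenable and that $\bbZ G$ has no zero divisors. Degrijse
\cite[Theorems A and B]{Degrijse} proved that $G$ is of type $FP$ if it is of
type $FP_{n-1}$ and $\cd G=n$, and that $G$ is solvable if $\cd G=2$. It is not
known whether the hypothesis on zero divisors is automatic. For non-amenable
groups its analogue over fields of positive characteristic can fail, even when
there is a finite two-dimensional classifying space \cite{OpenAI,Ivanov}.

The underlying finiteness principle goes back to \cite[Lemmas 4 and 5]{KLL}. If
$G$ satisfies the Atiyah Conjecture and its finite subgroups have bounded order,
then
\begin{equation}\label{eq:principle}
\text{every projective $\bbZ G$-module $P$ with $\dim_GP<\infty$ is finitely
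generated.}
\end{equation}
Arguments of this kind also enter the work of Jaikin-Zapirain and Linton on
coherence \cite{JZL}. One half of the proof needs no hypothesis on $G$
\cite[Lemma 4]{KLL}: a projective module $P$ is finitely generated as soon as
$\dim_G(P/M)=0$ for some finitely generated submodule $M$.


\section{Results}

Neither the Atiyah Conjecture nor the zero divisor conjecture is assumed below.

\begin{theorem}\label{the:amenable}
Let $G$ be an amenable group with $\cd G\le2$. Suppose that one of the following
conditions holds:
\begin{enumerate}
\item\label{it:FP2} $G$ is finitely presented or, more generally, of type $FP_2$;
\item\label{it:HNN} $G$ is an ascending HNN extension of a finitely generated
group;
\item\label{it:p} for some prime $p$, a subgroup of finite index in $G$ is
locally $p$-indicable.
\end{enumerate}
Then $G$ is solvable. Hence it is isomorphic to a subgroup of $\bbQ$ or to some
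$BS(1,n)$.
\end{theorem}

In a finitely generated group of subexponential growth, the kernel of a map onto
$\bbZ$ is finitely generated \cite{Rosset}. By condition~\ref{it:HNN}, such a
group is therefore $\bbZ^2$ or the Klein bottle group if it has cohomological
dimension two and infinite abelianization.

\begin{theorem}\label{the:projective}
\
\begin{enumerate}
\item\label{it:positive} The principle \eqref{eq:principle} holds for every
countable virtually residually $p$ group $G$.
\item\label{it:negative} Let $G$ be a group containing Hall's universal
countable locally finite group, and let $0<r<1$ be a real number. Then $\bbZ G$
has a projective left ideal $P$ which is not finitely generated and satisfies
$$\dim_GP=r,\qquad\bbZ\otimes_{\bbZ G}P\cong\bbZ.$$
The cyclic module $\bbZ G/P$ is flat but not projective.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:FP}
A countable virtually residually $p$ group $G$ of type $FP_{n-1}$ with
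$\cd G\le n$ is of type $FP$ if and only if its $n$-th $L^2$-Betti number is
finite.
\end{corollary}

The first part of Theorem~\ref{the:projective} puts no bound on the torsion. It
applies to the lamplighter group $\bbZ/2\wr\bbZ$, whose rational group ring has
infinitely many orthogonal idempotents and so violates the analogue of
\eqref{eq:principle} over $\bbQ$. Counterexamples over $\bbZ$ cannot be built
from orthogonal idempotents, because an idempotent matrix over $\bbZ G$ has
integral trace. The group in the second part can be taken finitely generated and
elementary amenable, since every countable elementary amenable group embeds in
such a group \cite{OO}.

Theorem~\ref{the:amenable} falls short of answering
Question~\ref{que:Kropholler} in dimension two. It leaves open the existence of
a finitely generated counterexample, which could not be of type $FP_2$. The
principle \eqref{eq:principle} for torsion-free amenable groups would exclude
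this, and Theorem~\ref{the:projective} shows that amenability alone does not
give that principle.

We indicate what the proofs take from earlier work. The reduction of
condition~\ref{it:FP2} to condition~\ref{it:HNN} is that of \cite{Degrijse},
where the zero divisor hypothesis is then needed to show that the base group is
of type $FP$. We first show that the base group has homological dimension
$\le1$. This uses a Novikov ring, in the spirit of Kochloukova \cite{Kochloukova}
and of Fisher and Linton \cite{FL}; the latter obtain a free base group under
the Atiyah Conjecture. We then exclude zero divisors by attaching an
indeterminate to each edge of the Cayley graph, which is a form of the Magnus
embedding. The arguments modulo $p$ rest on ideas of Strebel \cite{Strebel} and
of Howie and Schneebeli \cite{HS}.


\section{Proofs}

Let $G$ be generated by a finite set $S$. Choose an indeterminate $z_e$ for each
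edge $e$ of the Cayley graph. Let $R$ be the polynomial ring over $\bbQ$ in these
indeterminates and let $K$ be its field of fractions. For a chain
$\gamma=\sum_e\gamma_ee$ put $z^\gamma=\prod_ez_e^{\gamma_e}$. Let $V$ be the
$K$-vector space with basis $\{\delta_x\mid x\in G\}$. The formula
$$\delta_x\cdot w=z^{x\,c(w)}\,\delta_{x\bar w}$$
defines a $K$-linear right action of $F$, and hence of $\bbQ F$, on $V$. The
operator given by $w$ depends only on the chain $c(w)$.

\begin{lemma}\label{lem:integrality}
Let $G$ be finitely generated and amenable, and let $a\in\bbQ F$. For a finite
set $\Phi\subset G$ let $W_\Phi$ be the $K$-span of the vectors
$v_y=\delta_y\cdot a$ with $y\in\Phi$. Then there is an integer $n$ such that
$$\dim_KW_\Phi=n\,|\Phi|+o(|\Phi|).$$
\end{lemma}

\noindent{\bf Proof:}
We write $\dim_KW_\Phi$ as a sum of integers attached to the vertices, and show
that each of them is determined locally.

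For $x\in G$ define a $\bbZ$-grading $\deg_x$ by
$$\deg_x\delta_y=[\,y=x\,],\qquad
\deg_xz_e=[\,e\text{ starts at }x\,]-[\,e\text{ ends at }x\,],$$
where a bracket is $1$ if its statement holds and $0$ otherwise. It extends to
the elements of the exterior algebra of $V$ whose coordinates are Laurent
polynomials. The degrees along a path telescope, so $v_y$ is homogeneous of
degree $[\,y=x\,]$.

Put $d=\dim_KW_\Phi$. Take the exterior product of a basis of $W_\Phi$ chosen
among the $v_y$. Multiply it by a monomial so that its coordinates lie in $R$,
and divide by their greatest common divisor. We obtain a generator $\omega_\Phi$
of the line $\bigwedge^dW_\Phi$ whose coordinates have no common factor in $R$.
A divisor of a non-zero homogeneous polynomial is homogeneous, so $\omega_\Phi$
is homogeneous for each $\deg_x$. Denote its degree by $n_\Phi(x)\in\bbZ$. Since
$\sum_x\deg_xz_e=0$ and $\sum_x\deg_x\delta_y=1$, any one term of $\omega_\Phi$
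shows that
\begin{equation}\label{eq:sum}
\dim_KW_\Phi=\sum_{x\in G}n_\Phi(x).
\end{equation}

Fix $x$. Let $K_x\subset K$ be the field generated by the $z_e$ for the edges $e$
not incident with $x$. Let $R_x$ be the polynomial ring over $K_x$ in the
remaining indeterminates, of which there are at most $2|S|$. Give $K_x$ degree
zero for $\deg_x$. Call an exterior vector \emph{$x$-primitive} if its
coordinates lie in $R_x$ and have no common factor there. An $x$-primitive
generator of a line is unique up to a factor in $K_x^\times$. As $R_x$ is a
localization of the factorial ring $R$, the vector $\omega_\Phi$ is
$x$-primitive. Thus $n_\Phi(x)$ is the degree of any $x$-primitive generator of
$\bigwedge^dW_\Phi$.

Let $\ell$ bound the lengths of the words occurring in $a$, and let
$T\subset G$ be the ball of radius $\ell$ about $1$. If $y\notin xT$, then paths
of length $\le\ell$ from $y$ avoid $x$. Hence $v_y$ has coordinates in $K_x$ and
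does not involve $\delta_x$. Let $U$ be the $K_x$-span of the $v_y$ with
$y\in\Phi\setminus xT$.

If $x\notin\Phi T$, then $W_\Phi=KU$ and $n_\Phi(x)=0$. In general
$\bigwedge^dW_\Phi$ is generated by the exterior product of a $K_x$-basis of $U$
with at most $|T|$ further vectors $v_y$. After multiplication by a monomial,
the coordinates of this product lie in $R_x$ and have degree $\le2\ell|T|$ in
each of its indeterminates. The same bound holds after dividing by their
greatest common divisor. Therefore
\begin{equation}\label{eq:bound}
|n_\Phi(x)|\le4\ell\,|S|\,|T|+1\qquad\text{for all $\Phi$ and $x$.}
\end{equation}

Let $E$ be the finite-dimensional $K_x$-space spanned by the $\delta_y$ with
$y\in xT^2$. Put $U_0=U\cap E$ and choose a complement, so that
$U=U_0\oplus U_1$. Then
$$W_\Phi=KU_1\oplus W_0,\qquad\text{where}\quad
W_0=KU_0+\sum_{y\in\Phi\cap xT}Kv_y\subset KE.$$
Let $u$ be the exterior product of a $K_x$-basis of $U_1$. Since $U_1\cap E=0$,
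exterior multiplication by $u$ is an injective $K_x$-linear map on $\bigwedge E$.
After extension of scalars it thus preserves the $K_x$-span of the coordinates
of a vector, and so it preserves $x$-primitivity. It also preserves $\deg_x$.
Consequently $n_\Phi(x)$ is the degree of an $x$-primitive generator of the top
exterior power of $W_0$. In particular it depends only on $U_0$ and on
$\Phi\cap xT$.

Take $x=1$. The subspace $U_0$ of the finite-dimensional space $E$ increases
with $\Phi$. Hence there are a finite set $T'\supset T$ and an integer $n$ with
$n_\Phi(1)=n$ for all finite $\Phi\supset T'$. Left translation permutes the
$z_e$, the $\delta_y$ and the $v_y$ compatibly, which gives
$n_\Phi(x)=n_{x^{-1}\Phi}(1)$. So $n_\Phi(x)=n$ whenever $xT'\subset\Phi$. This
accounts for $|\Phi|-o(|\Phi|)$ terms of \eqref{eq:sum}. Only $o(|\Phi|)$ other
terms are non-zero, and these are bounded by \eqref{eq:bound}. \qed

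\begin{lemma}\label{lem:domain}
If $G$ is finitely generated and amenable and $\hd G\le1$, then $\bbQ G$ has no
zero divisors.
\end{lemma}

\noindent{\bf Proof:}
Suppose that $\alpha\beta=0$ with $\alpha=\sum\alpha_gg\neq0$ and
$\beta=\sum\beta_hh\neq0$. Choose a word $w_g\in F$ representing each $g\in G$.
Consider the finitely many cycles
$$c(w_gw_h)-c(w_{g'}w_{h'})\in P,$$
where $g,g'\in\supp\alpha$ and $h,h'\in\supp\beta$ satisfy $gh=g'h'$. By
\eqref{eq:flat} they are all fixed by a homomorphism
$\theta\colon\bbZ G^S\to P$. For $s\in S$ choose $u_s\in F$ with $\bar u_s=1$ and
$c(u_s)=-\theta(c(s))$. Define an endomorphism $\psi$ of $F$ by $\psi(s)=u_ss$.
It induces the identity on $G$, and
$$c(\psi(w))=c(w)-\theta(c(w))\qquad(w\in F),$$
because both sides are derivations and they agree on $S$.

Thus, for $g\in\supp\alpha$ and $h\in\supp\beta$, the chain $c(\psi(w_gw_h))$
depends only on the product $gh$. So does the action of $\psi(w_gw_h)$ on $V$.
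Put
$$a=\sum\alpha_g\psi(w_g),\qquad b=\sum\beta_h\psi(w_h).$$
The equation $\alpha\beta=0$ implies that $ab$ acts as zero on $V$.

The support of $\delta_y\cdot a$ is exactly $y\supp\alpha$. By
\eqref{eq:packing}, the integer attached to $a$ by Lemma~\ref{lem:integrality} is
positive. It is at most $1$, so it equals $1$. The same holds for $b$. Put
$T=\{1\}\cup\supp\alpha$. On the span of the $\delta_y$ with $y\in\Phi T$, the
operator $b$ has rank at least $|\Phi|-o(|\Phi|)$, so its kernel there has
dimension $o(|\Phi|)$. But this kernel contains the vectors $\delta_y\cdot a$
with $y\in\Phi$, and they span a space of dimension $|\Phi|-o(|\Phi|)$. This is a
contradiction. \qed

\begin{lemma}\label{lem:base}
Let $G$ be an ascending HNN extension of a finitely generated group $B$. If $G$
is amenable and $\cd G\le2$, then $\hd B\le1$.
\end{lemma}

\noindent{\bf Proof:}
Let $b_1,\dots,b_m$ generate $B$ and let $t$ be the stable letter, with
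$tBt^{-1}\subset B$. Define $\varphi\colon G\to\bbZ$ by $\varphi(B)=0$ and
$\varphi(t)=1$. Let $\Lambda\supset\bbZ G$ be the Novikov ring of those formal
sums $\sum\lambda_gg$, with $\lambda_g\in\bbZ$, whose support meets each set
$\{\varphi\ge k\}$ in a finite set.

Use $S=\{b_1,\dots,b_m,t\}$ in \eqref{eq:relation}. Let
$\pi\colon P\to\bbZ G^m$ be the injective map which deletes the $t$-coordinate.
Choose words $w_i$ in $b_1,\dots,b_m$ representing $tb_it^{-1}$, and put
$r_i=c(tb_i)-c(w_it)\in P$. The vectors $\pi(r_i)$ are the rows of a matrix
$A=tI-J$, where $J$ has entries in $\bbZ B$. Over $\Lambda$ this matrix has the
inverse $\sum_{k\ge0}(t^{-1}J)^kt^{-1}$. In particular the $r_i$ are linearly
independent over $\bbZ G$.

Let $f\colon P\to\bbZ G$ be a homomorphism, and let $\xi$ be the column with
entries $f(r_i)$. We claim that
\begin{equation}\label{eq:factor}
f(q)=\pi(q)A^{-1}\xi\qquad\text{for all }q\in P.
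\end{equation}
The difference of the two sides is a $\bbZ G$-map $P\to\Lambda$ which kills each
$r_i$. Let $\lambda$ be its value at $q$. Choose a finite set $T\ni1$ containing
the supports of the entries of $A$ and of $\pi(q)$. The elements $xq$ and $xr_i$
with $x\in\Phi$ generate an abelian group of rank at most $m|\Phi T|$, and the
$xr_i$ alone generate a subgroup of rank $m|\Phi|$. Hence the elements
$x\lambda$ with $x\in\Phi$ generate a group of rank $o(|\Phi|)$.

Suppose that $\lambda\neq0$, and let $T_0$ be the finite subset of $\supp\lambda$
on which $\varphi$ is maximal. By \eqref{eq:packing} there are at least
$|\Phi|/|T_0|^2$ elements $x\in\Phi$ for which the sets $xT_0$ are disjoint. The
corresponding elements $x\lambda$ are linearly independent, as one sees from the
terms on which $\varphi$ is maximal in a linear relation. This contradiction
proves \eqref{eq:factor}.

Let $Y$ be a right $\Lambda$-module. Since $P$ is a direct summand of a free
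module, the maps $\id\otimes f\colon Y\otimes_{\bbZ G}P\to Y$ separate points. By
\eqref{eq:factor} they all factor through $\id\otimes\pi$. Therefore
$\id\otimes\pi$ is injective and $H_2(G;Y)=0$.

Finally, let $X$ be a right $\bbZ B$-module. For each $k$, the span of
$\{g\in G\mid|\varphi(g)|\le k\}$ is a direct summand of $\Lambda$ as a left
$\bbZ B$-module. Thus $X\otimes_{\bbZ B}\bbZ G$ embeds in the right
$\Lambda$-module $Y=X\otimes_{\bbZ B}\Lambda$. The functor $H_2(G;-)$ is left
exact because $\cd G\le2$. By Shapiro's lemma,
$$H_2(B;X)=H_2(G;X\otimes_{\bbZ B}\bbZ G)\subset H_2(G;Y)=0.$$
Hence $\hd B\le1$. \qed

\bigskip
\noindent{\bf Proof of Theorem~\ref{the:amenable}:}
Assume condition~\ref{it:HNN}, and let $B$ be the base group. By
Lemmas~\ref{lem:base} and~\ref{lem:domain}, we have $\hd B\le1$ and $\bbZ B$ has
no zero divisors. If $\cd B$ were $2$, then $B$ would be of type $FP$ by
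\cite[Theorem A]{Degrijse}, and this would force $\cd B=\hd B\le1$. So
$\cd B\le1$ and $B$ is free \cite{Stallings}. Being amenable, $B$ is cyclic.
Hence $G$ is $\bbZ$ or $BS(1,n)$.

Assume condition~\ref{it:FP2}, with $G\neq1$. Then $G$ is infinite and the module
$P$ in \eqref{eq:relation} is finitely generated projective. The $L^2$-Betti
numbers of an infinite amenable group vanish \cite[Theorem 7.2]{Lueck2002}, so
$\dim_GP=|S|-1$. Amenable groups satisfy the Bass Conjecture \cite{BCM}, which
gives $\rk_\bbZ(\bbZ\otimes_{\bbZ G}P)=\dim_GP$. The cokernel $H_1(G;\bbZ)$ of
$\bbZ\otimes_{\bbZ G}P\to\bbZ^S$ is therefore infinite. By
\cite[Theorem A]{BS}, a group of type $FP_2$ which maps onto $\bbZ$ is an HNN
extension of a finitely generated group. Since $G$ has no free subgroup of rank
two, this extension is ascending. Thus condition~\ref{it:HNN} holds.

Assume condition~\ref{it:p}, and let $G_0$ be a locally $p$-indicable subgroup of
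finite index. Let $H\subset G_0$ be generated by $d\ge1$ non-trivial elements,
and let $P$ be the corresponding relation module. Suppose that $H_1(H;\bbZ)$ is
finite. Then the free abelian group $\bbZ\otimes_{\bbZ H}P$ has rank at least
$d$. So there is a map $\bbF_pH^d\to P/pP$ which is injective on coinvariants.
Howie and Schneebeli \cite{HS} proved that, for locally $p$-indicable $H$, a map
of projective $\bbF_pH$-modules which is injective on coinvariants is itself
injective. Now $P/pP$ is the module of cycles modulo $p$, and it embeds in
$\bbF_pH^{d-1}$. We obtain an injective map $\bbF_pH^d\to\bbF_pH^{d-1}$. If the
finite set $T$ supports its matrix, then $d|\Phi|\le(d-1)|\Phi T|$ for all finite
$\Phi\subset H$, contrary to amenability.

Hence every non-trivial finitely generated subgroup of $G_0$ maps onto $\bbZ$.
Then $\bbZ G_0$ has no zero divisors \cite{Higman}, and $G_0$ is solvable by
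\cite[Theorem B]{Degrijse}. So $G$ is elementary amenable, and it is metabelian
by \cite[Lemma 6]{KLL}. The last assertion of the theorem follows from
\cite[Theorem 5]{Gildenhuys}. \qed

\bigskip
We turn to Theorem~\ref{the:projective}. Write $\bbZ_p$ and $\bbQ_p$ for the
$p$-adic integers and the $p$-adic numbers. Let $\Gamma$ be a finite group. The
\emph{density} of a left ideal $V$ of $\bbQ\Gamma$ or $\bbQ_p\Gamma$ is
$d(V)=\dim V/|\Gamma|$. If $V$ is generated by an idempotent $f$, then $d(V)$ is
the coefficient $\tr f$ of $1$ in $f$. If $V\subset\bbQ\Gamma$ and
$p\nmid|\Gamma|$, then Maschke's argument shows that $\bbQ_pV$ is generated by an
idempotent of $\bbZ_p\Gamma$.

Fix $0<r<1$. Let $V$ be a left ideal of $\bbQ\Gamma$. Call the pair $(\Gamma,V)$
\emph{admissible} if $\varepsilon(V)\neq0$ and for every prime $p$ there is an
idempotent $f_p\in\bbZ_p\Gamma$ with
$$V\subset\bbQ_p\Gamma f_p,\qquad\tr f_p<r.$$
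For example, let $\Gamma=\bbZ/2^k\times\bbZ/3^k$ with $2^{-k}<r$, and let $V$ be
spanned by the sum of the group elements. This pair is admissible: take for
$f_p$ the average over the largest subgroup of order prime to $p$.

\begin{lemma}\label{lem:step}
Let $(\Gamma,V)$ be admissible and let $s<r$. Then there are an admissible pair
$(\Gamma',V')$ and an element $a\in V'\cap\bbZ\Gamma'$ such that
$\Gamma\subset\Gamma'$, $V\subset V'$, $d(V')\ge s$, and $va=v$ for all $v\in V$.
\end{lemma}

\noindent{\bf Proof:}
Choose idempotents $f_p$ as in the definition, and note that
$\varepsilon(f_p)=1$. Their traces take only finitely many values. After
increasing $s$ we may assume that $\tr f_p<s$ for all $p$. Choose $s'$ with
$s<s'<r$.

We first enlarge these idempotents. Put $H=(\bbZ/2)^k\times(\bbZ/3)^k$ and
$\Delta=\Gamma\times H$. For each $p$, one of the two factors of $H$ has order
prime to $p$. The primitive idempotents of the rational group algebra of that
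factor lie in $\bbZ_pH$ and have trace at most $2^{1-k}$. Take $k$ with
$2^{1-k}<r-s'$. Then for each $p$ there is a sum $h_p$ of such idempotents for
which
$$g_p=f_p+(1-f_p)h_p\in\bbZ_p\Delta$$
satisfies $s'<\tr g_p<r$. The element $g_p$ is an idempotent with $f_pg_p=f_p$
and $\varepsilon(g_p)=1$.

Next we pass to a group in which the idempotents for different primes can be
compared. Let $\Delta$ act freely on $N$ points with an even number of orbits,
and let $\Gamma'$ be the symmetric group on these points. Then $\Delta$ consists
of even permutations. An element $g\in\Delta$ of order $j>1$ is a product of
$N/j$ disjoint $j$-cycles. For such a permutation Fomin and Lulov
\cite{FominLulov} proved that every irreducible character $\chi$ of $\Gamma'$
satisfies
$$|\chi(g)|\le\frac{(N/j)!\;j^{N/j}}{(N!)^{1/j}}\;\chi(1)^{1/j}.$$
By Stirling's formula the fraction is $O\bigl(N^{(1-1/j)/2}\bigr)$. A non-linear
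irreducible character has degree at least $N-1$ when $N\ge5$. Hence
$\chi(g)/\chi(1)\to0$ as $N\to\infty$, uniformly over the non-linear $\chi$.

All irreducible representations of $\Gamma'$ are defined over $\bbQ$. By
Frobenius reciprocity, if $e\in\bbQ_p\Delta$ is an idempotent, the multiplicity
$m_\chi(e)$ of $\chi$ in $\bbQ_p\Gamma'e$ satisfies
$$\bigl|m_\chi(e)-\chi(1)\tr e\bigr|\le\sum_{1\neq g\in\Delta}|\chi(g)|.$$
The traces of the $f_p$ and $g_p$ lie in a finite set. We can therefore fix $N$
so large that, for all primes $p$ and all non-linear $\chi$,
$$m_\chi(f_p)\le s\chi(1)\le\lfloor s'\chi(1)\rfloor\le m_\chi(g_p).$$
Put $m_\chi=\lfloor s'\chi(1)\rfloor$ for these $\chi$. The two linear characters
are trivial on $\Delta$, so for them $m_\chi(f_p)=m_\chi(g_p)=1$, and we put
$m_\chi=1$.

Let $U=\bbQ\Gamma'V$. By semisimplicity there is a left ideal $V_0\supset U$ of
$\bbQ\Gamma'$ with the multiplicities $m_\chi$. For each $p$ there is also a left
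ideal $V_p$ of $\bbQ_p\Gamma'$ with the same multiplicities and with
$$\bbQ_pU\subset\bbQ_p\Gamma'f_p\subset V_p\subset\bbQ_p\Gamma'g_p.$$
Note that $s\le d(V_0)<r$.

It remains to move $V_0$ close to the $V_p$. Put
$Z=\{z\in\bbQ\Gamma'\mid Uz=0\}$. Again by semisimplicity, some module
automorphism of $\bbQ_p\Gamma'$ fixes $U$ pointwise and carries $\bbQ_pV_0$ onto
$V_p$. It is right multiplication by a unit $u_p\in1+\bbQ_pZ$. The rational
vector space $Z$ is dense in the product of the spaces $\bbQ_pZ$ over the
finitely many primes $p$ dividing $|\Gamma'|$. So there is $u\in1+Z$ such that
$$w_p=u_p^{-1}u\in1+p\,\bbZ_p\Gamma'$$
for all these primes. Each $w_p$ is a unit of $\bbZ_p\Gamma'$, and right
multiplication by it fixes $U$ pointwise. In particular $u$ is a unit of
$\bbQ\Gamma'$.

Put $V'=V_0u$. Then $U\subset V'$ and $d(V')=d(V_0)$. For $p$ dividing
$|\Gamma'|$ we have $\bbQ_pV'=V_pw_p$. Thus the idempotents
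$f'_p=w_p^{-1}f_pw_p$ and $g'_p=w_p^{-1}g_pw_p$ of $\bbZ_p\Gamma'$ satisfy
\begin{equation}\label{eq:sandwich}
U\subset\bbQ_p\Gamma'f'_p\subset\bbQ_pV'\subset\bbQ_p\Gamma'g'_p,
\qquad\tr g'_p<r.
\end{equation}
For the other primes, \eqref{eq:sandwich} holds with $f'_p=g'_p$ an idempotent of
$\bbZ_p\Gamma'$ generating $\bbQ_pV'$. Hence $(\Gamma',V')$ is admissible.

The conditions $a\in V'$ and $va=v$ for all $v\in V$ form a system of linear
equations over $\bbQ$ in the coefficients of $a$. By \eqref{eq:sandwich} this
system has the solution $f'_p\in\bbZ_p\Gamma'$ for every prime $p$. The Smith
normal form shows that it has a solution in $\bbZ\Gamma'$. \qed

\bigskip
\noindent{\bf Proof of Theorem~\ref{the:projective}:}
\ref{it:positive}. Let $P$ be projective with $\dim_GP<\infty$. Restriction to a
subgroup of finite index preserves projectivity and multiplies the dimension by
the index. So we may assume that $G$ is residually $p$. Choose a descending
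chain of normal subgroups of $p$-power index with trivial intersection, and let
$Q_1,Q_2,\dots$ be the quotients.

Regard $P$ as a direct summand of a free module. A finite family
$q=(q_1,\dots,q_k)$ in $P$ then gives the rows of a finite matrix over $\bbZ G$.
Let $\rho(q)$ be the dimension of the $\caln(G)$-submodule of
$\caln(G)\otimes_{\bbZ G}P$ which it generates. Let $\rho_i(q)$ be the
$\bbQ$-dimension, divided by $|Q_i|$, of the $\bbQ Q_i$-submodule of
$\bbQ Q_i\otimes_{\bbZ G}P$ which it generates. L\"uck's approximation theorem
\cite{Lueck1994} says that $\rho_i(q)\to\rho(q)$. Moreover
$\dim_GP=\sup_q\rho(q)$ by \cite[Theorem 6.7]{Lueck2002}.

Put $m=\dim_{\bbF_p}(\bbF_p\otimes_{\bbZ G}P)$. The ring $\bbZ_{(p)}Q_i$ is local
with residue field $\bbF_p$. Projective modules over a local ring are free, so
$\bbZ_{(p)}Q_i\otimes_{\bbZ G}P$ is free of rank $m$. Therefore $\rho_i(q)\le m$
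for every $q$. If the images of $q_1,\dots,q_k$ in $\bbF_p\otimes_{\bbZ G}P$ are
linearly independent, then $q$ gives a basis of a direct summand of this free
module, and $\rho_i(q)=k$. Passing to the limit, we find $\dim_GP=m$. Thus $m$ is
finite, and some family $q$ has $\rho(q)=m$. The submodule $M\subset P$ which it
generates satisfies $\dim_G(P/M)=0$ by additivity. Hence $P$ is finitely
generated by \cite[Lemma 4]{KLL}.

\smallskip
\ref{it:negative}. Repeated use of Lemma~\ref{lem:step} gives an increasing
sequence of admissible pairs $(\Gamma_n,V_n)$ with $d(V_n)\to r$. It also gives
elements $a_n\in V_{n+1}\cap\bbZ\Gamma_{n+1}$ with $va_n=v$ for all $v\in V_n$.
In particular
$$a_na_{n+1}=a_n,\qquad\varepsilon(a_n)=1.$$
Hall's group contains every countable locally finite group \cite{Hall}, so we may
regard $\bigcup_n\Gamma_n$ as a subgroup of $G$. Let $P$ be the ascending union
of the left ideals $\bbZ Ga_n$.

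Each finite subset of $P$ is fixed by right multiplication by some $a_n$. Hence
$\bbZ G/P$ is flat by \eqref{eq:flat}. It is countably presented, so it has
projective dimension $\le1$ \cite[Lemma 4.4]{Bieri}, and $P$ is projective. By
flatness the inclusion $P\subset\bbZ G$ remains injective after tensoring with
any right module. Therefore $\bbZ\otimes_{\bbZ G}P\cong\varepsilon(P)=\bbZ$, and
$$\caln(G)\otimes_{\bbZ G}P\cong\bigcup_n\caln(G)a_n=\bigcup_n\caln(G)V_n.$$
The module $\caln(G)V_n$ is generated by an idempotent of trace $d(V_n)$, so
$\dim_GP=r$.

If $P$ were finitely generated, the flat module $\bbZ G/P$ would be finitely
presented and thus projective. If $\bbZ G/P$ were projective, then $P$ would be
generated by an idempotent of $\bbZ G$, and $r$ would be an integer. So neither
is the case. \qed

\bigskip
\noindent{\bf Proof of Corollary~\ref{cor:FP}:}
There is a projective resolution $0\to P_n\to\dots\to P_0\to\bbZ\to0$ in which
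$P_0,\dots,P_{n-1}$ are finitely generated. The $n$-th $L^2$-Betti number lies
between $\dim_GP_n-\dim_GP_{n-1}$ and $\dim_GP_n$. If it is finite, then $P_n$ is
finitely generated by Theorem~\ref{the:projective}. Conversely, if $G$ is of type
$FP$, then all its $L^2$-Betti numbers are finite. \qed


\end{document}
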